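\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\G}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fJ}{{\mathfrak J}}
\newcommand{\EL}{{\rm EL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\St}{{\rm St}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\whGamma}{\widehat{\Gamma}}
\newcommand{\whN}{\widehat{N}}

\begin{document}

\title{Renormalizable groups without amenable normal subgroups}
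\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification}. Primary: 20E36, 20F65; Secondary: 20E18, 20H25, 22D25, 37B05}
\thanks{Keywords: scale-invariant groups, renormalization, Cantor actions, amenable radical, $C^*$-simplicity}

\begin{abstract}
A finitely generated group is strongly scale-invariant if it has a proper self-embedding of finite index whose iterated images have finite intersection. Nekrashevych and Pete asked whether such a group must be virtually nilpotent. Its profinite completion always has an infinite solvable normal subgroup, which accounts for the whole index of the embedding. We show that the group itself need not have any amenable normal subgroup. We construct a $C^*$-simple group $\G$ with property (T), and a self-embedding $\vp$ of finite index, such that $\bigcap_n \vp^n(\G)$ is trivial. Every non-trivial normal subgroup of $\G$ contains a non-abelian free group, and $\G$ embeds densely in the discriminant group of the associated Cantor action. The construction is explicit, and uses elementary matrices over a ring of operators on $\mF_2[[t]]$.
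\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $\G$ be a finitely generated group. Following Hurder, Lukina and van Limbeek \cite{HLvL}, we call an injective homomorphism $\vp \colon \G \to \G$ a \emph{renormalization} if $1 < [\G : \vp(\G)] < \infty$. The group is \emph{strongly scale-invariant} if it has a renormalization for which $\bigcap_{n \geq 0} \vp^n(\G)$ is finite. The model is multiplication by $2$ on $\mZ^d$. More generally, an expanding map of a closed manifold induces such a renormalization of the fundamental group, and that group is virtually nilpotent by Gromov's theorem \cite{Gromov}.

Benjamini conjectured that $\G$ is virtually nilpotent whenever it is \emph{scale-invariant}, meaning that it has a descending chain of finite index subgroups, all isomorphic to $\G$, with finite intersection. Nekrashevych and Pete \cite{NP} disproved this using lamplighter groups, solvable Baumslag--Solitar groups and affine groups over $\mZ$. They asked whether the conclusion holds for strongly scale-invariant groups \cite[Question~1.1]{NP}. Positive answers were given by van Limbeek \cite{vL} when all the subgroups $\vp^n(\G)$ are normal, by Der\'e \cite{Dere} for virtually polycyclic groups (see also \cite{Wardell}), and by Der\'e and Pengitore \cite{DP} for a class of solvable groups of finite abelian ranks.

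The evidence which applies to arbitrary groups is profinite. A renormalization defines an action of $\G$ on the Cantor space $X_{\vp} = \varprojlim \G/\vp^n(\G)$. Let $\whGamma_{\vp}$ be the closure of the image of $\G$ in the homeomorphism group of $X_{\vp}$. Building on work of Reid \cite{Reid}, it is shown in \cite[Theorem~5.3]{HLvL} that
\begin{equation}\label{eq-splitting}
\whGamma_{\vp} = \whN_{\vp} \rtimes \cD_{\vp} \ .
\end{equation}
Here the \emph{discriminant} $\cD_{\vp}$ is the isotropy group of the base point, and $\vp$ induces an automorphism of it. The normal subgroup $\whN_{\vp}$ is contracted by $\vp$, and is pro-nilpotent and solvable (see \cite[Section~3]{vL}). If $\cD_{\vp}$ and $\bigcap_n \vp^n(\G)$ are both finite, then $\G$ is virtually nilpotent \cite[Theorem~1.5]{HLvL}.

By \eqref{eq-splitting}, the action on $X_{\vp}$ is an affine action on a solvable group. This suggests a statement of Bieberbach type, far weaker than virtual nilpotence: a strongly scale-invariant group should contain translations, or at least some infinite amenable normal subgroup. The scale-invariant groups of Nekrashevych and Pete listed above all have infinite abelian normal subgroups. Our main result is that even this weak statement is false.

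\begin{thm}\label{thm-main}
There exist a finitely generated group $\G$ and a renormalization $\vp$ of $\G$ such that:
\begin{enumerate}
\item $\bigcap_{n \geq 0} \vp^n(\G)$ is the trivial group;
\item every non-trivial normal subgroup of $\G$ contains a non-abelian free group;
\item $\G$ is $C^*$-simple and has Kazhdan's property (T).
\end{enumerate}
\end{thm}

Recall that a group is $C^*$-simple if its reduced $C^*$-algebra is simple. Theorem~\ref{thm-main} shows that the answer to the question of Nekrashevych and Pete is negative, and that it stays negative if ``virtually nilpotent'' is replaced by any property which forces a non-trivial amenable normal subgroup. The same applies to Benjamini's conjecture. For the Cantor action we obtain:

\begin{thm}\label{thm-dynamics}
For $\G$ and $\vp$ as in Theorem~\ref{thm-main}, the action of $\G$ on $X_{\vp}$ is effective and topologically free, and $\G$ intersects both factors in \eqref{eq-splitting} trivially. In particular, the projection $\G \to \cD_{\vp}$ is injective with dense image.
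\end{thm}

Van Limbeek asked in \cite[Section~1]{vL} whether renormalizable groups can be classified in terms of nilpotent groups. In the examples discussed there, the index of $\vp$ is carried by an invariant nilpotent subquotient. No description of this kind is possible in general.

\begin{cor}\label{cor-series}
For $\G$ and $\vp$ as in Theorem~\ref{thm-main}, there is no series $1 = N_0 \subset \cdots \subset N_r = \G$ of normal subgroups with $\vp(N_i) \subset N_i$, such that each factor is either amenable or is mapped onto itself by $\vp$.
\end{cor}

The group $\G$ has elements of order $2$. We do not decide the question of Nekrashevych and Pete for torsion-free groups or for linear groups.

We now outline the construction. In Section~\ref{sec-operators} we introduce a graded ring of operators on $\mF_2((t))$, which behaves in certain respects like a free algebra. In Section~\ref{sec-ring} we use it to build a finitely generated matrix ring $S$ with a self-embedding $\psi$ of index $32$. The subring $\psi(S)$ is cut out by a derivation with values in a faithful $S$-module. This replaces the abelian normal subgroup of the earlier examples. The use of a derivation is modeled on the constructions of Noetherian domains whose completions have nilpotent elements, as in \cite{GL}. The triangular shape which gives finite generation is modeled on the groups of Abels \cite{Abels}.

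The group $\G$, defined in Section~\ref{sec-group}, has finite index in $\EL_4(S)$. It acts affinely on $\mF_2[[t]]^{20}$, and $\vp$ is the composition of $\psi$ with a suitable inner automorphism. As proposed in \cite[Section~2]{NP}, the task is then to show that the fixed point of the corresponding contraction has trivial isotropy. In Section~\ref{sec-fixed} we find all linear relations satisfied by this point. In Section~\ref{sec-isotropy} we show that none of them comes from an invertible matrix other than the identity, by an analysis of leading terms in the spirit of Cohn's weak algorithm \cite{Cohn}. Section~\ref{sec-amenable} treats amenable subgroups and completes the proofs, and Section~\ref{sec-problems} lists open problems.

\section{Operators on power series}\label{sec-operators}

In this section, we define the operators used throughout the paper and prove two independence results. All rings have characteristic $2$ and are unital. We keep minus signs where they make a formula easier to read.

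\subsection{Independent series}

Let $\cO = \mF_2[[t]]$, $V = \mF_2((t))$ and $y = 1+t$. For a $2$-adic integer $c$, put $t_c = y^c - 1 \in t\cO$. If $c$ is a $2$-adic unit, let $\sigma_c$ be the continuous automorphism of the field $V$ with $\sigma_c(y) = y^c$. These automorphisms are distinct, they preserve the $t$-adic valuation, and $\sigma_c \sigma_{c'} = \sigma_{cc'}$. Set
$$\mu = \sigma_{1/3} \ , \qquad \gamma = \sigma_{1/5} \ , \qquad F = \mF_2(y^c \mid c \in \mZ[1/15]) \subset V \ .$$
Then $\mu$ and $\gamma$ generate a group isomorphic to $\mZ^2$, which preserves the field $F$. Define
$$z = 1 + t + t\mu(t) + t\mu(t)\mu^2(t) + \cdots \ , \qquad \zeta = \sigma_7(z) \ .$$
These are units of $\cO$, and they satisfy
\begin{equation}\label{eq-z}
z = 1 + t\,\mu(z) \ , \qquad \zeta = 1 + t_7\,\mu(\zeta) \ .
\end{equation}
For $n \in \mZ$, put $z_n = \gamma^n(z)$ and $\zeta_n = \gamma^n(\zeta)$. The next proof adapts to characteristic $2$ a standard argument for first order difference equations; compare \cite{Kubota}.

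\begin{prop}\label{prop-independent}
The series $z_n$ and $\zeta_n$, for $n \in \mZ$, are algebraically independent over $F$.
\end{prop}
\proof
These are the series $\sigma_c(z)$ for $c \in \cC = \{5^n, \, 7 \cdot 5^n \mid n \in \mZ\}$, and $\sigma_c(z) = 1 + t_c\,\mu(\sigma_c(z))$. We first prove two facts about $F$.
\begin{enumerate}
\item[(a)] If $u \in F^{\times}$ and $u/\mu(u)$ is a finite product $\prod_{c \in \cC} t_c^{m_c}$ with $m_c \in \mZ$, then all $m_c = 0$.
\item[(b)] For $c \in \cC$ and $j \geq 0$, the equation $u = 1 + t_c^{2^j} \mu(u)$ has no solution in $F$.
\end{enumerate}
In both cases, take $N$ large, put $\omega = y^{1/15^N}$, and write $\mu(u) = q(\omega)$ for a rational function $q$. Then $u = q(\omega^3)$. For the finitely many $c$ involved, $k_c = 5^N c$ is an integer prime to $6$, and $t_c = \omega^{3^N k_c} - 1$.

Suppose that (a) fails. Among the $c$ with $m_c \ne 0$, choose the one with $k_c$ largest, and sum the orders of vanishing over the primitive $k_c$-th roots of unity in $\overline{\mF}_2$. Cubing permutes these points and is unramified at them, so the sum is zero for $q(\omega^3)/q(\omega)$. For the product, the sum is $m_c$ times the number of these points. This is a contradiction.

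The equation in (b) reads $q(\omega^3) = 1 + (\omega^r - 1) q(\omega)$ with $r > 0$. Comparing orders shows that $q$ has no pole at $0$. Then $q(0) = 1 - q(0)$, which is impossible in characteristic $2$.

Now suppose that finitely many of the series $\sigma_c(z)$ satisfy a polynomial relation. Extend $\mu$ to the polynomial ring $F[Z]$ in the corresponding variables by $\mu(Z_c) = (Z_c - 1)/t_c$. The ideal of relations is $\mu$-invariant, and $\mu$ preserves leading monomials for the degree-lexicographic order. So a non-zero relation $R$ with least leading monomial satisfies $\mu(R) = \lambda R$ with $\lambda \in F^{\times}$. Among all non-constant polynomials which satisfy an equation of this form, choose $R$ of least total degree.

Introduce new variables with $\mu(Z'_c) = Z'_c/t_c$, and expand $R(Z + Z') = \sum_m R_m(Z) (Z')^m$ over multi-indices $m$. Then $\mu(R_m) = \lambda \, (\prod_c t_c^{m_c}) R_m$. For $m \ne 0$ the polynomial $R_m$ has smaller degree than $R$, so it is constant. By (a), only one of these constants is non-zero. Hence, up to a scalar, $R = Z^m - u$ with $u \in F$ and $(Z + Z')^m = Z^m + (Z')^m$. This forces $Z^m = Z_c^{2^j}$ for some $c$ and $j$. The equation $\mu(R) = \lambda R$ now gives $u = 1 + t_c^{2^j}\mu(u)$, contrary to (b).
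\endproof

We will use the fields
$$K = F(z_n, \zeta_n \mid n \in \mZ) \ , \quad K' = F(z_n \mid n \in \mZ) \ , \quad K_n = F(z_0, \ldots, z_n, \zeta_0, \ldots, \zeta_n) \ .$$
By \eqref{eq-z}, each power of $\mu$ sends each of the variables $z_n, \zeta_n$ to a polynomial of degree one over $F$ in the same variable. The automorphism $\gamma$ shifts the indices by one.

\subsection{A graded ring of operators}

We identify an element of $V$ with the operator of multiplication by it. For an operator $\tau$ and $b \in V$, we write $\tau b$ for the composition and $\tau(b)$ for the value. Distinct field automorphisms are linearly independent, so we have rings of operators on $V$ given by the direct sums
$$\fA = \bigoplus_{j \in \mZ, \, n \geq 0} K \mu^j \gamma^n \qquad \supset \qquad \fB = \bigoplus_{j \in \mZ, \, n \geq 0} K_n \, \mu^j \gamma^n \ .$$
They are domains, since $\mZ^2$ is an ordered group, and their elements map $K$ into $K$. We grade them by the exponent of $\gamma$. The \emph{degree} of an element, row or matrix $u$ is the largest degree of a non-zero homogeneous component, and this component is denoted by $u^{\circ}$. We set $\deg 0 = -\infty$.

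The point of the definition of $\fB$ is that in a product of homogeneous elements, two consecutive factors share only the variables of one index. The other variables can therefore be used to recognize the factors.

\begin{defn}\label{def-letter}
For $m \geq 1$, a \emph{letter of type $m$} is an element $\zeta_1^{-m} c \, \mu\gamma^3 \in \fB$ with $c \in F(z_0, z_3)^{\times}$.
\end{defn}

For $s \in \mZ$, let $K^{(s)}$ be the field generated over $F$ by all the variables except $\zeta_s$. For $m \geq 0$, let $\fA(s,m)$ consist of the elements of $\fA$ whose coefficients all lie in the $K^{(s)}$-span of $\{\mu^j(\zeta_s)^{-m} \mid j \in \mZ\}$.

\begin{lemma}\label{lem-markers}
\begin{enumerate}
\item The elements $1$ and $\mu^j(\zeta_s)^{-m}$, for $j \in \mZ$ and $m \geq 1$, are linearly independent over $K^{(s)}$. In particular, the sum $\sum_{m \geq 0} \fA(s,m)$ is direct.
\item Let $u \in \fB$ be homogeneous of degree $n$, let $\xi_1, \ldots, \xi_r$ be letters of types $m_1, \ldots, m_r$, let $v \in \fB$, and let $n < s < n + 3r$. Then $u \xi_1 \cdots \xi_r v \in \fA(s,m)$, where $m = m_i$ if $s = n + 3i - 2$, and $m = 0$ if $s$ is not of this form.
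\end{enumerate}
\end{lemma}
\proof
For $j > 0$, iterating \eqref{eq-z} gives $\zeta_s = a_j + b_j \mu^j(\zeta_s)$ with $a_j, b_j \in F$ and $a_j \equiv 1$ modulo $t$. So no two of the linear polynomials $\mu^j(\zeta_s)$, $j \in \mZ$, are proportional. Uniqueness of partial fractions gives (1).

For (2), move all automorphisms to the right. The coefficients coming from $u$ involve only indices $\leq n$, and those coming from $v$ involve only indices $\geq n + 3r$. The letter $\xi_i$ contributes an element of $K'$ times some $\mu^j(\zeta_{n+3i-2})^{-m_i}$.
\endproof

\section{A renormalizable ring}\label{sec-ring}

In this section, we construct the ring $S$, its self-embedding and its derivation.

Put $f = t_{75}/t \in \mF_2[t]$, so that $f \equiv 1$ modulo $t$. Let $T \subset \fB$ be the subring generated by
$$\mu \ , \quad \gamma \ , \quad t \ , \quad f^{-1} \ , \quad z^{\pm 1} \ , \quad \zeta^{\pm 1} \ .$$
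Every element of $T$ maps $t^k\cO$ into itself, for all $k \in \mZ$. For $w \in \{\mu, \gamma, \mu\gamma, \gamma^2\}$, the element $f_w = w^{-1}(t)/t$ is a polynomial dividing $f$, hence a unit of $T$, and $t w t^{-1} = w f_w$. Thus conjugation by $t$ is an automorphism of $T$. In particular, $tT = Tt$, and
$$\Theta(\tau) = t \tau t^{-1} z^{-1}$$
defines an additive bijection of $T$. It satisfies $\Theta(\tau\tau') = t\tau t^{-1}\,\Theta(\tau')$. For $k \in \mZ$, put
$$\eta_k = \Theta^k(\gamma) = \gamma \, (f_{\gamma}/z)^k \in T \ .$$

\begin{lemma}\label{lem-delta}
There is a homomorphism of left $T$-modules $\delta \colon \sum_k T\eta_k \to V$ with $\delta(\tau\eta_k) = \tau(t^k)$. It takes values in $K$ and satisfies $\delta \circ \Theta = t\,\delta$.
\end{lemma}
\proof
Suppose that $\sum_k \tau_k \eta_k = 0$. Let $b_k \in K_n$ be the coefficient of $w = \mu^j\gamma^n$ in $\tau_k$. The coefficient of $w\gamma$ in the sum is $\sum_k b_k \xi^k$, where $\xi = (w\gamma)(f_{\gamma}/z)$. Now $\xi$ is a non-constant rational function of $z_{n+1}$ over $F$, so it is transcendental over $K_n$. Hence all $b_k = 0$. Thus the $\eta_k$ are a basis of a free left $T$-module, and $\delta$ is well-defined. Finally, $\delta(\Theta(\tau\eta_k)) = (t\tau t^{-1})(t^{k+1}) = t\,\tau(t^k)$.
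\endproof

Put $r_0 = \eta_1 - t\eta_0 = \gamma f_{\gamma}(z^{-1} - t)$, and let $\cR$ be the set of the seven elements
$$r_0 \ , \quad \mu r_0 \ , \quad \gamma r_0 \ , \quad (\mu - 1)\eta_0 \ , \quad (\gamma - 1)\eta_0 \ , \quad (z - 1 - t\mu z)\eta_0 \ , \quad (\zeta - 1 - t_7\mu\zeta)\eta_0 \ .$$
By \eqref{eq-z}, $\delta$ vanishes on $\cR$. Define left ideals of $T$ by
$$P_0 = \sum_{r \in \cR, \, k \in \mZ} T\,\Theta^k(r) \ , \qquad P = P_0 + T\eta_0 \ .$$
Then $\delta(P_0) = 0$ and $\delta(P) \subset \cO$.

\begin{lemma}\label{lem-index}
$\Theta(P)$ is a left ideal of $T$, contained in $P$ with index $2$.
\end{lemma}
\proof
We have $\Theta(P) = P_0 + T\eta_1 = P_0 + Tt\eta_0 \subset P$. The left ideal $I = \{\tau \in T \mid \tau\eta_0 \in \Theta(P)\}$ contains $Tt = tT$. By the choice of $\cR$, it contains $g - 1$ for $g = \mu, \gamma, z, \zeta, f$, and therefore also for $g = z^{-1}, \zeta^{-1}, f^{-1}$. So the subring $\mF_2 + I$ contains the generators of $T$, and the index is at most $2$. It equals $2$ because $\delta(\Theta(P)) \subset t\cO$ and $\delta(\eta_0) = 1$.
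\endproof

The left ideal $P_0$ was defined by infinitely many generators. We now produce them from finitely many matrices. Let $W = \{\gamma, \mu\gamma, \gamma^2\}$. Each $r \in \cR$ is a sum $\sum_{w \in W} r_w$ with $r_w \in T \cap Kw$. Let $\bar r = (r_w)_{w \in W} \in T^3$ be the corresponding row. Let $\one_n$ denote the column of $n$ ones, and put
$$D = {\rm diag}(f_w/z)_{w \in W} \in \GL_3(T) \ , \qquad L = \sum_{r \in \cR, \, k \in \mZ} T \, \bar r D^k \subset T^3 \ .$$
Applying $\Theta$ to the entries of $\bar r D^k$ gives $\bar r D^{k+1}$. Hence $\Theta^k(r) = \bar r D^k \one_3$, and
\begin{equation}\label{eq-L}
LD = L \ , \qquad \Theta(L) = L \ , \qquad L\one_3 = P_0 \ .
\end{equation}

Let $\cL = T \oplus L \oplus P \subset T^5$, and let $\fJ$ be the left ideal of $M_5(T)$ consisting of the matrices whose rows all lie in $\cL$. Using blocks of sizes $1, 3, 1$, define the subring
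$$S_0 = \left\{ \begin{pmatrix} \lambda & 0 & 0 \\ 0 & A & B\one_3 \\ 0 & 0 & \lambda \end{pmatrix} \ \Big| \ \lambda \in \mF_2 \ , \ A, B \in \mF_2[D^{\pm 1}] \right\} \subset M_5(T) \ .$$
By \eqref{eq-L} we have $\cL S_0 \subset \cL$. Hence
$$S = S_0 \oplus \fJ$$
is a ring, and $\fJ$ is a two-sided ideal of $S$. The sum is direct because the entries in the last four columns have degree at most zero for elements of $S_0$, and have no component of degree zero for elements of $\fJ$.

For $s = s_0 + j \in S$, let $\e(s) \in \mF_2$ be the entry $\lambda$ of $s_0$. Let $\partial(s) \in (\cO \cap K)^5$ be obtained by applying $\delta$ to the last column of $j$. The map $\e$ is a ring homomorphism. Finally, put
$$\Delta = {\rm diag}(t, tz, tz, tz, tz) \ , \qquad \psi(s) = \Delta s \Delta^{-1} \ .$$

\begin{prop}\label{prop-ring}
The ring $S$ is finitely generated, and $\psi$ is an injective endomorphism of $S$ whose image has index $32$. For $s, s' \in S$ we have
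\begin{equation}\label{eq-derivation}
\partial(ss') = s\,\partial(s') + \partial(s)\,\e(s') \ , \qquad \partial(\psi(s)) = \Delta\,\partial(s) \ , \qquad \e(\psi(s)) = \e(s) \ .
\end{equation}
\end{prop}
\proof
The ring $S_0$ is finitely generated. Add to its generators the five matrix units of the first column. Add also the matrices which vanish outside the first row, and whose first row is $(\tau, 0, 0)$ for a generator $\tau$ of $T$, or $(0, \bar r, 0)$ for $r \in \cR$, or $(0, 0, \eta_0)$. By \eqref{eq-L}, the ring so generated contains every element of $\fJ$ supported in the first row. Left multiplication by the matrix units then gives all of $\fJ$.

The matrix $\Delta$ commutes with $S_0$. On an element of $\fJ$, the map $\psi$ conjugates the first column by $t$, applies $\Theta$ to the other columns, and multiplies the last four rows on the left by the unit $z$. So $\psi(\fJ)$ consists of the matrices with rows in $T \oplus L \oplus \Theta(P)$, and has index $2^5$ in $\fJ$ by Lemma~\ref{lem-index}. This description and Lemma~\ref{lem-delta} give the last two formulas in \eqref{eq-derivation}.

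For $s' \in \fJ$, the first formula is the $T$-linearity of $\delta$. For $s \in \fJ$ and $s' \in S_0$, it follows from $\delta(L\one_3) = 0$. For $s, s' \in S_0$, both sides vanish.
\endproof

For $j \geq 1$, define homogeneous elements of $T$ of degree $2$ by
$$\pi_j = \mu\gamma\eta_0 \quad \mbox{if} \ j \equiv 0, 1 \pmod 5 \ , \qquad \pi_j = \mu\gamma r_0 \quad \mbox{otherwise} \ .$$
Since $r_0, \mu r_0, \gamma r_0 \in \cR$, the module $L$ contains the three rows with one entry $\mu\gamma r_0$ and two entries zero. Therefore
\begin{equation}\label{eq-pi}
\mbox{$\fJ$ contains every matrix whose $j$-th column has entries in $T\pi_j$, for $1 \leq j \leq 5$.}
\end{equation}
We write $\nu = \mu\gamma^3$. Then $\gamma\pi_j = C_j\nu$, where $C_j \in F(z_3)^{\times}$, and $C_j = 1$ for $j \equiv 0, 1 \pmod 5$. In particular, $\gamma\zeta^{-m}\pi_j = \zeta_1^{-m}C_j\nu$ is a letter of type $m$.

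\section{The group and its renormalization}\label{sec-group}

In this section, we define $\G$ and $\vp$, and reduce part (1) of Theorem~\ref{thm-main} to a statement about one isotropy group.

\subsection{Elementary groups}

For a ring $R$, let $E_{ij}(a)$ denote the elementary matrix with entry $a$ in position $(i,j)$, $i \ne j$. Let $\EL_n(R)$ be the group generated by these matrices, and $\St_n(R)$ the Steinberg group. We use three known results, valid for associative rings and $n \geq 3$.
\begin{enumerate}
\item[(E1)] If $R$ is finitely generated, then $\EL_n(R)$ is finitely generated and has property (T) \cite{EJ}.
\item[(E2)] For an ideal $I$, the normal closure in $\EL_n(R)$ of the matrices $E_{ij}(a)$ with $a \in I$ is generated as a group by the elements $E_{ji}(r)E_{ij}(a)E_{ji}(-r)$ with $a \in I$ and $r \in R$. This is classical; see \cite[Lemma~1]{VZ}.
\item[(E3)] If $R$ has stable rank one, for instance if $R$ is finite, then $K_2(n,R) = \ker(\St_n(R) \to \EL_n(R))$ injects into $K_2(R)$, and so is central in $\St_n(R)$ \cite{vdK,ST}.
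\end{enumerate}
The following consequence is standard; compare \cite{KS}.

\begin{lemma}\label{lem-EL}
If $R$ is a finitely generated $\mF_2$-algebra and $R' \subset R$ is a subring of finite index, then $\EL_4(R')$ has finite index in $\EL_4(R)$.
\end{lemma}
\proof
The kernel $I_1$ of the left action of $R'$ on $R/R'$ is a right ideal of $R$ of finite index. The annihilator $I$ of the right module $R/I_1$ is a two-sided ideal of finite index, contained in $R'$. As $R$ is finitely generated, $I$ is finitely generated as a left ideal, so $R/I^2$ is finite.

Let $E$ be the normal closure of the elementary matrices with entries in $I^2$. For $a, b \in I$ and distinct $i, j, k$, we have $E_{ij}(ab) = [E_{ik}(a), E_{kj}(b)]$. The conjugates of $E_{ik}(a)$ and $E_{kj}(b)$ by $E_{ji}(r)$ are products of elementary matrices with entries in $I$. So $E \subset \EL_4(R')$ by (E2). The group $\EL_4(R)/E$ is a quotient of $\St_4(R/I^2)$. The latter group is perfect, and its center has finite index by (E3). It is therefore finite by Schur's theorem.
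\endproof

We apply $\e$, $\partial$ and $\psi$ entrywise to matrices over $S$, and regard $M_4(S)$ as a subring of $M_{20}(T)$. We also write $\Delta$ for a block diagonal matrix made of copies of $\Delta$.

\begin{defn}\label{def-group}
$\G$ is the kernel of $\e \colon \EL_4(S) \to \GL_4(\mF_2)$.
\end{defn}

By (E1), the infinite group $\G$ is finitely generated and has property (T). By Proposition~\ref{prop-ring} and Lemma~\ref{lem-EL}, $\psi$ is an injective endomorphism of $\G$ with image of finite index.

\subsection{The affine model}

By \eqref{eq-derivation}, the group of all $g \in \EL_4(S)$ with $\e(g)\one_4 = \one_4$ acts on $\cO^{20}$ by
$$g \cdot \xi = g\xi + \partial(g)\one_4 \ ,$$
and $\psi(g) \cdot (\Delta\xi) = \Delta(g \cdot \xi)$. This group contains $\G$.

For $1 \leq k \leq 12$ and $1 \leq i, j \leq 10$, put $m(k,i,j) = 2^{100k + 10i + j}$. These are distinct powers of $2$. Define matrices of sizes $10$ and $20$ by
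\begin{equation}\label{eq-X}
X_k = \left( \gamma\,\zeta^{-m(k,i,j)}\,\pi_j \right)_{i,j} \ , \qquad B_k = \begin{pmatrix} 0 & 1 \\ 1 & X_k \end{pmatrix} \ , \qquad h = B_1 B_2 \cdots B_{12} \ .
\end{equation}
By \eqref{eq-pi}, $X_k \in M_2(\fJ)$. So $B_k \in \EL_4(S)$, and $\e(B_k)$ is a permutation matrix of order $2$ which does not depend on $k$. Thus $h \in \G$. Define
$$\vp(g) = h\,\psi(g)\,h^{-1} \ , \qquad \alpha(\xi) = h \cdot (\Delta\xi) \ , \qquad H = h\Delta \in \GL_{20}(\fB) \ .$$
Then $\vp$ is an injective endomorphism of $\G$ with image of finite index, and $\vp(g) \cdot \alpha(\xi) = \alpha(g \cdot \xi)$. The linear part $H$ of $\alpha$ maps $t^n\cO^{20}$ onto $t^{n+1}\cO^{20}$ for all $n \in \mZ$. So $\alpha$ is a contraction, and has a unique fixed point $x \in \cO^{20}$.

\begin{lemma}\label{lem-fix}
Every element of $\bigcap_n \vp^n(\G)$ fixes $x$.
\end{lemma}
\proof
If $g = \vp^n(g')$, then $g \cdot x = \alpha^n(g' \cdot x) \equiv \alpha^n(x) = x$ modulo $t^n$.
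\endproof

\section{The fixed point}\label{sec-fixed}

The equation $\alpha(x) = x$ shows that $(1 - H)x \in K^{20}$. In this section, we prove that all linear relations satisfied by $x$ over $\fB$, modulo $K$, follow from this one.

\begin{prop}\label{prop-relations}
If a row $\rho \in \fB^{20}$ satisfies $\rho x \in K$, then $\rho \in \fB^{20}(1 - H)$.
\end{prop}

We first rewrite the fixed point equation as a system of first order in $\nu$. Writing columns of length $20$ as pairs, define $Y_0, \ldots, Y_{13} \in \cO^{10}$ by
\begin{equation}\label{eq-Y}
(Y_{13}, Y_{12}) = \Delta x \ , \qquad (Y_k, Y_{k-1}) = B_k \cdot (Y_{k+1}, Y_k) \quad \mbox{for} \ k = 12, \ldots, 1 \ .
\end{equation}
Then $(Y_1, Y_0) = \alpha(x) = x$, so $Y_{13} = \Delta Y_1$ and $Y_0 = \Delta^{-1}Y_{12}$. For $j = 5, 10$ we have $\delta(\gamma\zeta^{-m}\pi_j) = \zeta_1^{-m}$. Put $\beta_j = 1$ for these two values of $j$, and $\beta_j = 0$ otherwise. Then \eqref{eq-Y} says that
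$$Y_{k-1,i} - Y_{k+1,i} = \sum_{j=1}^{10} \zeta_1^{-m(k,i,j)} \left( C_j\,\nu(Y_{k,j}) + \beta_j \right) \ .$$
For the column $Y = (Y_1, \ldots, Y_{12})$ of length $120$, we write this system as
\begin{equation}\label{eq-system}
JY = Z \left( C\,\nu(Y) + \beta \right) \ .
\end{equation}
Here $C$ is diagonal and invertible. The matrix $Z$ is block diagonal with blocks $(\zeta_1^{-m(k,i,j)})_{i,j}$. It is invertible, as the terms in the expansion of the determinant of a block are distinct powers of $\zeta_1$. The matrix $J$ has entries in $F(z)$ and is also invertible. Indeed, a vector $Y'$ in its kernel has $Y'_{k-1} = Y'_{k+1}$ for $1 \leq k \leq 12$, so $Y'_0$ and $Y'_1$ are fixed by $\Delta$ and hence vanish.

\begin{lemma}\label{lem-generic}
The elements $1$ and $\mu^l\gamma^n(Y_{k,i})$, for $l \in \mZ$, $0 \leq n \leq 2$, $1 \leq k \leq 12$ and $1 \leq i \leq 10$, are linearly independent over $K$.
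\end{lemma}
\proof
Let $\Lambda$ be a finite set of automorphisms $\mu^l\gamma^n$ with $0 \leq n \leq 2$, containing the identity. Let ${\mathbf Y}$ be the column formed by the $\lambda(Y)$ for $\lambda \in \Lambda$, followed by the entry $1$. Let $\cI$ be the space of rows $a$ over $K$ with $a{\mathbf Y} = 0$. We must show that $\cI = 0$.

Applying $\lambda$ to \eqref{eq-system} gives $\lambda(Y) = \lambda(J^{-1}Z)\left(\lambda(C)\,\nu(\lambda(Y)) + \beta\right)$. Together these equations read ${\mathbf Y} = {\mathbf A}\,\nu({\mathbf Y})$, where ${\mathbf A}$ is an invertible matrix over $K'(\zeta_1, \zeta_2, \zeta_3)$. The space of rows which annihilate $\nu({\mathbf Y})$ is $\nu(\cI)$, so
\begin{equation}\label{eq-invariance}
\cI{\mathbf A} = \nu(\cI) \ .
\end{equation}

Let $\Sigma$ be the finite set of $n \in \mZ$ such that $\zeta_n$ occurs in the reduced echelon basis of $\cI$. This is the smallest set for which $\cI$ has a basis over $K'(\zeta_n \mid n \in \Sigma)$. The corresponding set for $\nu(\cI)$ is $\Sigma + 3$. By \eqref{eq-invariance},
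$$\Sigma + 3 \subset \Sigma \cup \{1,2,3\} \ , \qquad \Sigma \subset (\Sigma + 3) \cup \{1,2,3\} \ .$$
If $\Sigma$ were non-empty, the first inclusion would give $\max\Sigma \leq 0$, and the second would give $\min\Sigma \geq 1$. Hence $\cI$ and $\nu(\cI)$ are defined over $K'$.

Let $a = ((a_{\lambda})_{\lambda \in \Lambda}, a_*) \in \cI$ have entries in $K'$, and put $b_{\lambda} = a_{\lambda}\,\lambda(J^{-1})$. The row $a{\mathbf A} \in \nu(\cI)$ is the relation
$$a_* + \sum_{\lambda, k, i, j} \lambda(\zeta_1)^{-m(k,i,j)} \, (b_{\lambda})_{k,i} \ \lambda\!\left( C_j\,\nu(Y_{k,j}) + \beta_j \right) = 0 \ .$$
This writes $a{\mathbf A}$ as a combination of rows over $K'$, with coefficients $1$ and $\lambda(\zeta_1)^{-m(k,i,j)}$. These coefficients are linearly independent over $K'$, by Lemma~\ref{lem-markers}(1) for $s = 1, 2, 3$. Since $\nu(\cI)$ is defined over $K'$, each of the rows lies in $\nu(\cI)$. That is,
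$$a_* = 0 \ , \qquad (b_{\lambda})_{k,i} \ \lambda\!\left( C_j\,\nu(Y_{k,j}) + \beta_j \right) = 0 \quad \mbox{for all} \ \lambda, k, i, j \ .$$
If $\cI \ne 0$, we can take $a \ne 0$, and then some $(b_{\lambda})_{k,i} \ne 0$. The choice $j = 5$ gives $Y_{k,5} + 1 = 0$. This is an element of $\cI$ with entries in $K'$ and with $a_* \ne 0$, which we have just excluded.
\endproof

\proof \emph{(of Proposition~\ref{prop-relations})}
Let $M = J - ZC\nu \in M_{120}(\fB)$, so that $MY = Z\beta \in K^{120}$. We have $x = (Y_1, \Delta^{-1}Y_{12}) = QY$ for a matrix $Q$ over $F(z)$. Since $ZC$ is invertible over $K$, division with remainder gives
$$\rho Q = \tau M + \rho' \ , \qquad \tau, \rho' \in \fA^{120} \ , \qquad \deg\rho' \leq 2 \ .$$
Then $\rho' Y \in K$, so $\rho' = 0$ by Lemma~\ref{lem-generic}. The homogeneous components now satisfy $\tau_n J = (\rho Q)_n + \tau_{n-3}ZC\nu$. By induction on $n$, it follows that $\tau \in \fB^{120}$.

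Consider the left $\fB$-module $\fB^{20}/\fB^{20}(1 - H)$. Let $\bar x$ be the column formed by the classes of the standard basis rows. Then $H\bar x = \bar x$, and $\rho\bar x$ is the class of $\rho$. Define $\bar Y$ from $\bar x$ as in \eqref{eq-Y}, using the linear action of the matrices $B_k$. The same computation as before gives $\bar x = Q\bar Y$ and $M\bar Y = 0$. Hence $\rho\bar x = \tau M\bar Y = 0$.
\endproof

\section{Trivial isotropy}\label{sec-isotropy}

In this section, we prove that the isotropy group of $x$ in $\G$ is trivial. A row over $\fB$ is \emph{unimodular} if its product with some column over $\fB$ equals $1$. The rows of an invertible matrix are unimodular. Let $e_1, \ldots, e_{20}$ be the standard basis rows.

\begin{prop}\label{prop-rigid}
If $v \in \fB^{20}$ is unimodular and $v - e_i \in \fB^{20}(1 - H)$, then $v = e_i H^n$ for some $n \in \mZ$.
\end{prop}

\subsection{Growth of degrees}

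Extend the definition of $X_k$ to all $k \in \mZ$ by $X_{k+12} = \Delta X_k \Delta^{-1}$. The $(i,j)$ entry of $X_k$ is then a letter of type $m(k,i,j)$, where $k$ is read modulo $12$.

\begin{lemma}\label{lem-injective}
If $u \in \fB^{10}$ is a non-zero homogeneous row and $A \in \fB^{10}$ is a non-zero column, then $uX_kA \ne 0$. In particular, $uX_k \ne 0$.
\end{lemma}
\proof
By Lemma~\ref{lem-markers} with $s = \deg u + 1$, the terms $u_i (X_k)_{ij} A_j$ lie in distinct summands $\fA(s,m)$. One of them is non-zero, as $\fB$ is a domain.
\endproof

For a row $\rho \in \fB^{20}$, define rows $u_k = u_k(\rho) \in \fB^{10}$ for all $k \in \mZ$ by
\begin{equation}\label{eq-recurrence}
(u_0, u_1) = \rho \ , \qquad u_{k+1} = u_{k-1} + u_k X_k \ .
\end{equation}
Each pair $(u_k, u_{k+1})$ is the product of $\rho$ with an element of $\GL_{20}(\fB)$. By \eqref{eq-X} we have $\rho H = (u_{12}, u_{13})\Delta$, and hence
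\begin{equation}\label{eq-shift}
u_k(\rho H) = u_{k+12}(\rho)\,\Delta \ .
\end{equation}

\begin{lemma}\label{lem-profile}
For $\rho \ne 0$ there are integers $a = a(\rho)$ and $b = b(\rho)$ such that, with $c = c(\rho) = \lfloor (b-a)/6 \rfloor$,
\begin{align*}
\deg u_k &= a + 3k \ , & u_{k+1}^{\circ} &= u_k^{\circ} X_k && \mbox{for} \ k > c \ , \\
\deg u_k &= b - 3k \ , & u_{k-1}^{\circ} &= u_k^{\circ} X_k && \mbox{for} \ k < c \ .
\end{align*}
Moreover $a + b \geq -6$, with equality if $\rho$ is a standard basis row.
\end{lemma}
\proof
Put $d_k = \deg u_k$. Call $k$ \emph{ascending} if $d_k + 3 > d_{k-1}$, and \emph{descending} if $d_k + 3 > d_{k+1}$. If $k$ is ascending, then \eqref{eq-recurrence} and Lemma~\ref{lem-injective} give $d_{k+1} = d_k + 3$ and $u_{k+1}^{\circ} = u_k^{\circ}X_k$, and $k+1$ is ascending. Symmetrically, if $k$ is descending, then $d_{k-1} = d_k + 3$ and $u_{k-1}^{\circ} = u_k^{\circ}X_k$, and $k-1$ is descending.

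Two consecutive terms are never both zero. So for each $k$, either $k$ is ascending or $k-1$ is descending. Non-zero rows have non-negative degree, so the indices are neither all ascending nor all descending. Thus the ascending indices form a set $\{k > c\}$, and all $k < c$ are descending. This gives the displayed formulas for suitable $a$ and $b$.

As $c$ is not ascending, $d_c + 3 \leq d_{c-1}$. If the inequality is strict, then $d_{c+1} = d_{c-1}$. Otherwise $d_{c-1} \geq d_{c+1} > d_c - 3 = d_{c-1} - 6$, because $c+1$ is ascending. In both cases the number $d_{c-1} - d_{c+1} = b - a - 6c$ lies in $[0,6)$, which identifies $c$. Finally, $a + b = d_{c-1} + d_{c+1} - 6 \geq -6$. For a standard basis row, $c$ is the index of the zero term among $u_0, u_1$, and $d_{c-1} = d_{c+1} = 0$.
\endproof

Set $a(0) = b(0) = -\infty$. The sequence $u_k(\rho)$ is additive in $\rho$. So $a(\rho + \rho') \leq \max\{a(\rho), a(\rho')\}$, with equality if $a(\rho) \ne a(\rho')$, and the same holds for $b$. By \eqref{eq-shift},
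\begin{equation}\label{eq-ab}
a(\rho H) = a(\rho) + 36 \ , \qquad b(\rho H) = b(\rho) - 36 \ .
\end{equation}

\subsection{Unimodular rows}

The next lemma says that the forward growth and the backward growth of a unimodular row cannot come from two well separated summands.

\begin{lemma}\label{lem-split}
Suppose that $v = v' + v''$ is non-zero, with $b(v') \leq b(v) - 18$ and $a(v'') \leq a(v) - 18$. Then $v$ is not unimodular.
\end{lemma}
\proof
We have $a(v') = a(v)$ and $b(v'') = b(v)$. With $k = c(v)$, it follows that $c(v') \leq k - 3$ and $c(v'') \geq k + 3$. Put $p_j = u_j(v')$ and $q_j = u_j(v'')$. The first line of Lemma~\ref{lem-profile} applies to $p_j$ for $j \geq k-2$, and the second line applies to $q_j$ for $j \leq k+2$. Let
$$N = \deg q_k = b(v) - 3k \ , \qquad N' = \deg p_{k+1} = a(v) + 3k + 3 \ .$$
The formula for $c(v)$ gives $N - 3 < N' \leq N + 3$. Thus $\deg p_k \leq N$ and $\deg q_{k+1} < N'$.

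If $v$ is unimodular, there are columns $A$ and $A'$ with
$$(p_k + q_k)A + (p_{k+1} + q_{k+1})A' = 1 \ .$$
Let $n = \max\{N + \deg A, \, N' + \deg A'\}$. Then $n > 0$, since $N = \deg q_{k+2} + 6$ and $N' = \deg p_{k-2} + 9$. Let $A_0$ and $A_0'$ be the components of $A$ and $A'$ of degrees $n - N$ and $n - N'$. They are not both zero. The component of degree $n$ of the equation is
\begin{equation}\label{eq-top}
q_k^{\circ}A_0 + \chi\,p_k^{\circ}A_0 + p_{k+1}^{\circ}A_0' = 0 \ ,
\end{equation}
where $\chi = 1$ if $\deg p_k = N$, and $\chi = 0$ otherwise. We have
$$q_k^{\circ} = q_{k+2}^{\circ}X_{k+2}X_{k+1} \ , \qquad p_k^{\circ} = p_{k-2}^{\circ}X_{k-2}X_{k-1} \ , \qquad p_{k+1}^{\circ} = p_{k-2}^{\circ}X_{k-2}X_{k-1}X_k \ .$$
Apply Lemma~\ref{lem-markers}(2) with $s = N - 5$. This is possible because
$$\deg p_{k-2} \leq \deg q_{k+2} = s - 1 \ , \qquad s < \min\{N, N'\} \ .$$
The first term of \eqref{eq-top} lies in the sum of the spaces $\fA(s, m(k+2,i,j))$. The other terms lie in the sum of $\fA(s,0)$ and the spaces $\fA(s, m(k',i,j))$ with $k' \in \{k-2, k-1, k\}$. These two sets of types are disjoint, so the first term $q_{k+1}^{\circ}X_{k+1}A_0$ vanishes. Lemma~\ref{lem-injective} gives $A_0 = 0$. Then $p_k^{\circ}X_kA_0' = 0$, so $A_0' = 0$ as well, a contradiction.
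\endproof

\proof \emph{(of Proposition~\ref{prop-rigid})}
By \eqref{eq-ab}, we can choose $n \in \mZ$ so that $e = e_iH^n$ satisfies $|a(e) - a(v)| \leq 18$. Since $a(e) + b(e) = -6 \leq a(v) + b(v)$, we also have $b(e) \leq b(v) + 18$. The rows $e$ and $e_i$ are congruent modulo $\fB^{20}(1-H)$, so $v - e = \rho - \rho H$ for some $\rho \in \fB^{20}$.

Suppose that $\rho \ne 0$. By \eqref{eq-ab}, $a(v - e) = a(\rho) + 36$ and $b(v - e) = b(\rho)$. Hence
\begin{equation}\label{eq-bounds}
a(\rho) \leq \max\{a(v), a(e)\} - 36 \ , \qquad b(\rho) \leq \max\{b(v), b(e)\} \ .
\end{equation}
In particular, $a(\rho) \leq a(v) - 18$ and $b(\rho H) \leq b(v) - 18$.

If $a(e) \leq a(v) - 18$, then Lemma~\ref{lem-split} applies with $v' = -\rho H$ and $v'' = e + \rho$. If $b(e) \leq b(v) - 18$, it applies with $v' = e - \rho H$ and $v'' = \rho$. Both cases are impossible, as $v$ is unimodular. So $a(v) < a(e) + 18$ and $b(v) < b(e) + 18$. But then \eqref{eq-bounds} gives $a(\rho) + b(\rho) < a(e) + b(e) = -6$, contrary to Lemma~\ref{lem-profile}. Thus $\rho = 0$ and $v = e$.
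\endproof

\begin{thm}\label{thm-isotropy}
The isotropy group of $x$ in $\G$ is trivial.
\end{thm}
\proof
If $g \cdot x = x$, then $(g - 1)x = -\partial(g)\one_4 \in K^{20}$. By Propositions~\ref{prop-relations} and \ref{prop-rigid}, for each $i$ there is an integer $n$ with $e_i g = e_i H^n$. The row $e_i g$ maps $\cO^{20}$ onto $\cO$, while $e_i H^n$ maps $\cO^{20}$ onto $t^n\cO$. So $n = 0$ for each $i$, and $g = 1$.
\endproof

\section{Amenable subgroups}\label{sec-amenable}

In this section, we complete the proofs of the results stated in the Introduction. A subgroup $A \subset \G$ is \emph{residually normal}, or \emph{confined}, if some finite set $\Phi \subset \G \setminus \{1\}$ meets every conjugate of $A$. Non-trivial normal subgroups have this property. Kennedy proved that a discrete group is $C^*$-simple if and only if it has no amenable residually normal subgroup \cite[Theorem~1.1]{Kennedy}.

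Here $E_{ij}$ denotes an elementary matrix in $\GL_{20}(T)$. For $i \ne j$ and $\tau \in T$, the group $\G$ contains $E_{ij}(\tau\pi_j)$. It also contains $E_{ij}(\tau)$ if $j \equiv 1 \pmod 5$. When $i$ and $j$ lie in different blocks of size $5$, this follows from \eqref{eq-pi} and the definition of $\cL$. Otherwise, use $E_{ij}(a) = [E_{ik}(1), E_{kj}(a)]$ with $k \equiv 1 \pmod 5$ in another block.

\begin{lemma}\label{lem-position}
For a finite set $\Phi \subset \G \setminus \{1\}$, there is $\kappa \in \G$ such that no element of $\kappa\Phi\kappa^{-1}$ has its first row in $Te_1$.
\end{lemma}
\proof
For $N \geq 1$ and $2 \leq j \leq 20$, put $\rho_j = \gamma^N\zeta^{-j}\pi_j$. This is $\gamma^{N-1}$ times a letter of type $j$. Let $\kappa_N = \prod_j E_{1j}(\rho_j) \in \G$, with first row $\rho = (1, \rho_2, \ldots, \rho_{20})$. The first row of $\kappa_N g \kappa_N^{-1}$ lies in $Te_1$ if and only if $\rho g = \lambda\rho$ for some $\lambda \in T$. It suffices to show that for $g \ne 1$ this happens for at most one $N > \deg g$.

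Suppose that $\rho g = \lambda\rho$ and $N > \deg g$. Then $\lambda = g_{11} + \sum_{j \geq 2} \rho_j g_{j1}$. If $g_{j1} \ne 0$ for some $j \geq 2$, then the sum is non-zero by Lemma~\ref{lem-markers} with $s = N$. In that case $\deg\lambda \geq N + 2$, and $\deg\lambda\rho \geq 2N + 4 > \deg\rho g$, a contradiction. So $g_{j1} = 0$ for $j \geq 2$, and $\lambda = g_{11}$ is left invertible in $T$. Only non-negative powers of $\mu$ and $\gamma$ occur in $T$, so $g_{11} \in K$.

For $i \geq 2$ we have $g_{1i} + \sum_{j \geq 2} \rho_j g_{ji} = g_{11}\rho_i$. Separating the summands $\fA(N,m)$ shows that $g$ is diagonal, with $\rho_i g_{ii} = g_{11}\rho_i$. If this holds for both $N$ and $N + d$ with $d > 0$, then $\gamma^d(g_{11}) = g_{11}$. As $\gamma$ shifts the variables, $g_{11} \in F$. A rational function $q$ with $q(\omega^{5^d}) = q(\omega)$ is constant, so $g_{11} = 1$. Then all $g_{ii} = 1$, and $g = 1$.
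\endproof

\begin{prop}\label{prop-free}
Every residually normal subgroup $A$ of $\G$ contains a non-abelian free group.
\end{prop}
\proof
Let $\Phi \subset \G \setminus \{1\}$ be a finite set which meets every conjugate of $A$. By Lemma~\ref{lem-position}, we can assume that no $g \in \Phi$ has its first row in $Te_1$. The same then holds for $g^{-1}$. Let $v$ be the column with entries $v_1 = 0$ and $v_j = \gamma^{jN}$ for $j \geq 2$. For $N$ large, comparing degrees shows that $e_1gv \ne 0$ and $e_1g^{-1}v \ne 0$ for all $g \in \Phi$.

For $\tau \in T\gamma$, put $U(\tau) = 1 + v\tau e_1 \in \G$. Then $U$ is an injective homomorphism on the infinite additive group $T\gamma$. For each $\tau$, there is $g \in \Phi$ with $U(\tau)gU(\tau)^{-1} \in A$, and some $g$ occurs for three values of $\tau$. After conjugating $A$, we can assume that these values are $0, \tau_1, \tau_2$. Put $U'(\tau) = gU(\tau)g^{-1}$. Then $A$ contains $g_l = U(\tau_l)U'(\tau_l)^{-1}$ for $l = 1, 2$.

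For a column $\xi \in T^{20}$, put $p(\xi) = e_1\xi$ and $p'(\xi) = e_1g^{-1}\xi$. Multiplication by $U(\tau)$ preserves $p(\xi)$ and adds $(e_1g^{-1}v)\,\tau\,p(\xi)$ to $p'(\xi)$. Multiplication by $U'(\tau)$ preserves $p'(\xi)$ and adds $(e_1gv)\,\tau\,p'(\xi)$ to $p(\xi)$. The sets
$$\Omega = \{\xi \mid \deg p'(\xi) > \deg p(\xi)\} \ , \qquad \Omega' = \{\xi \mid \deg p(\xi) > \deg p'(\xi)\}$$
are disjoint, and contain $v$ and $gv$ respectively. A non-zero $\tau \in T\gamma$ has positive degree, so $U(\tau)\Omega' \subset \Omega$ and $U'(\tau)\Omega \subset \Omega'$. By the ping-pong lemma, the images of $U$ and $U'$ generate their free product. Since $\tau_1$, $\tau_2$ and $\tau_1 - \tau_2$ are non-zero, no syllable cancels when a reduced word in $g_1, g_2$ is put in normal form. So $g_1$ and $g_2$ generate a free group of rank two.
\endproof

\proof \emph{(of Theorem~\ref{thm-main})}
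By Section~\ref{sec-group}, $\G$ is an infinite finitely generated group with property (T), and $\vp$ is injective with image of finite index. Lemma~\ref{lem-fix} and Theorem~\ref{thm-isotropy} give (1), and in particular $\vp(\G) \ne \G$. Proposition~\ref{prop-free} gives (2). Together with Kennedy's theorem, it also shows that $\G$ is $C^*$-simple.
\endproof

\proof \emph{(of Theorem~\ref{thm-dynamics})}
The isotropy group in $\G$ of the base point of $X_{\vp}$ is $\bigcap_n \vp^n(\G) = 1$. So the action is effective, and $\G \cap \cD_{\vp} = 1$. The orbit of the base point is free and dense, so the action is topologically free. The group $\G \cap \whN_{\vp}$ is solvable and normal in $\G$, so it is trivial by Theorem~\ref{thm-main}(2). The last assertion follows, as $\G$ is dense in $\whGamma_{\vp}$.
\endproof

\proof \emph{(of Corollary~\ref{cor-series})}
Let $N_i$ be the first non-trivial term of such a series. It is not amenable by Theorem~\ref{thm-main}(2), and $\vp(N_i) \ne N_i$ by Theorem~\ref{thm-main}(1).
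\endproof

\section{Problems}\label{sec-problems}

Our construction depends on the continuous automorphisms of the field $\mF_2((t))$, which have no analog for the fields of $p$-adic numbers. It also depends on elementary matrices, which have finite order in positive characteristic.

\begin{prob}
Let $\G$ be a strongly scale-invariant group which is torsion-free, or linear. Must $\G$ be virtually nilpotent? Must it at least have a non-trivial abelian normal subgroup?
\end{prob}

The proof of Proposition~\ref{prop-ring} gives generators for $S$, but no control of the relations. We do not know whether the group in Definition~\ref{def-group} is finitely presented.

\begin{prob}
Does there exist a finitely presented strongly scale-invariant group with no non-trivial amenable normal subgroup?
\end{prob}

\end{document}
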